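# Band overlap in all dimensions, and the Bethe–Sommerfeld conjecture with variable leading coefficients in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a periodic elliptic operator of order $m$ on $\mathbb R^d$, $d\ge2$, with a strongly convex principal symbol $h(\xi)$ and an arbitrary smooth perturbation of lower order. We prove that at least $\rho^{(d-1)/2-\varepsilon}$ spectral bands contain the interval with centre $\rho^m$ and radius $\rho^{m-(d+1)/2-\varepsilon}$. In the plane we prove the same for even principal symbols $h(x,\xi)$ whose flow has one Diophantine invariant graph. In particular, every smooth periodic planar metric close to a flat or Liouville metric has finitely many spectral gaps. We also reduce the smoothness of $V$ needed in the Bethe–Sommerfeld theorem for $-\Delta+V$ from about $d\,3^d$ derivatives to $2d^2$.

## 1. Results

Let $d\ge2$ and $m>0$. Let $\Gamma\subset\mathbb R^d$ be any lattice, $\Gamma^*$ its dual (so $\gamma\cdot n\in2\pi\mathbb Z$), and $\Omega,\Omega^*$ fundamental domains. Write $\mathbb T^d=\mathbb R^d/\Gamma$ and $D=-i\nabla$, and let $\operatorname{Op}$ denote Weyl quantization. Fix a smooth function $0\le\chi\le1$ on $\mathbb R^d$, equal to $1$ for $|\xi|\le1$ and supported in $|\xi|<2$. We study
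$$H=\operatorname{Op}\big((1-\chi(\xi))h+h_1\big)+h_2(D)$$
under the following assumptions.

- The function $h(x,\xi)$ is smooth and positive for $\xi\neq0$, periodic in $x$, and positively homogeneous of degree $m$ in $\xi$. The Hessian $\partial_\xi^2h$ is positive definite on the tangent spaces of $\{h(x,\cdot)=1\}$.
- The symbol $h_1$ is real and periodic, and $|\partial_x^\alpha\partial_\xi^\beta h_1|\le C_{\alpha\beta}\langle\xi\rangle^{m-\sigma-|\beta|}$ for some $\sigma\in(0,1]$.
- The function $h_2$ is real, continuous and compactly supported. It serves to include symbols such as $|\xi|^m$ that are not smooth at $0$.

The $j$-th band is the range of the $j$-th Bloch eigenvalue $\lambda_j(k)$. Let $\mathfrak m(\lambda)$ be the number of bands containing $\lambda$. Let $\zeta(\lambda)$ be the largest $t$ such that one band contains $[\lambda-t,\lambda+t]$. We write $\lambda=\rho^m$.

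### Previous results

**Constant leading coefficients.** Parnovski [P] proved that $-\Delta+V$ has finitely many gaps for smooth $V$ in all dimensions; see also Veliev [Ve]. Barbatis and Parnovski [BP] treated $h=|\xi|^m$ with perturbations of order less than $m-1$. They obtained $\mathfrak m\ge1$, with $\zeta\ge c\rho^{m-d-1}$ for $d\ge3$ and $\zeta\ge c\rho^{m-6}$ for $d=2$. Parnovski and Sobolev [PS3] allowed all orders less than $m$, with $\zeta\ge c\rho^S$ for some $S$. Ivrii [I2] allowed strongly convex $h(\xi)$, with a lower bound for $\zeta$ of size at most $\rho^{m-1-(d-1)^2}$.

**Strong overlap.** For $-\Delta+V$ in dimensions $2,3,4$ one has the much stronger bounds
$$\mathfrak m(\lambda)\ge c\lambda^{(d-1)/4},\qquad \zeta(\lambda)\ge c\lambda^{(3-d)/4};\tag{1}$$
see [DT, Sk, PS2]. The lattice point methods behind them require $d$ to be small compared with $m$ [PS1, PS2, Sh], or the lattice to be rational [Sk]. It is remarked in [P] that the estimates (1) "do not seem likely to hold in high dimensions".

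**Variable leading coefficients.** Vorobets [Vo] proved finiteness of the number of gaps for planar media that admit separation of variables. Ammari, Gao and Qiu [AGQ] recently constructed bounded measurable $G$ for which $-\operatorname{div}G\nabla$ on $\mathbb R^2$ has infinitely many gaps. They conjecture that this cannot happen for continuous $G$. I know of no earlier positive result for an open set of leading coefficients.

**Finite smoothness.** Rough potentials are covered in dimensions $2$ and $3$ [DT, Ka]. For general $d$ and $\Gamma$, the best explicit condition I know is Veliev's [Ve]: $V\in H^s_{\rm loc}$ with $s\ge\frac{3d-1}2(3^d+d+2)+\frac{d3^d}4+d+6$.

### New results

For $d=2$, a *Diophantine torus* of $h$ is a smooth graph $\{(x,\xi(x)):x\in\mathbb T^2\}\subset\{h=1\}$ with two properties. It is invariant under the Hamiltonian flow of $h$. The flow on it is smoothly conjugate to $x\mapsto x+t\omega_0$, where $|\omega_0\cdot n|\ge c|n|^{1-\nu}$ for some $\nu\ge2$ and all $n\in\Gamma^*\setminus0$.

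**Theorem 1.** *Assume one of the following.*

**(A)** *$d\ge2$ and $h$ does not depend on $x$.*

**(B)** *$d=2$, $h_2=0$, $h(x,-\xi)=h(x,\xi)$, and $h$ has a Diophantine torus.*

*Then for every $\varepsilon>0$ and all large $\rho$, the interval*
$$\big[\rho^m-\rho^{\,m-\frac{d+1}2-\varepsilon},\ \rho^m+\rho^{\,m-\frac{d+1}2-\varepsilon}\big]$$
*is contained in each of at least $\rho^{\frac{d-1}2-\varepsilon}$ bands of $H$. In particular, the spectrum contains a half-line.*

Thus the exponent $m-d-1$ of [BP] becomes $m-\frac{d+1}2-\varepsilon$, for perturbations of every order less than $m$. Up to a factor $\lambda^{-\varepsilon}$, the bounds (1) hold in all dimensions and for all lattices, also with a periodic magnetic potential.

**Corollary 2.** *Let $d=2$. Among even symbols $h$ as above, having a Diophantine torus is an open condition in $C^\infty(\mathbb T^2\times S^1)$. It holds if $h$ does not depend on $x$. It also holds if $\Gamma=\mathbb Z^2$ and $h=|\xi|^2/(f_1(x_1)+f_2(x_2))$ with $f_i>0$.*

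*Consequently, let $G(x)$ be a smooth, periodic, real symmetric matrix that is sufficiently $C^\infty$-close to a constant positive definite matrix or to $(f_1+f_2)^{-1}I$. Then $(D-\mathbf a)\cdot G(D-\mathbf a)+V$ has finitely many gaps for all smooth real periodic $\mathbf a$ and $V$. So does the Laplace–Beltrami operator of the metric $G^{-1}$.*

**Theorem 3.** *If $V\in C^s(\mathbb R^d)$ is real and periodic and $s>(3d^2+2d-3)/2$, then the spectrum of $-\Delta+V$ contains a half-line.*

So $s=2d^2$ always suffices. For $d=5$, the class $C^{42}$ replaces $H^{2065}_{\rm loc}$.

Theorem 1 assumes standard symbol estimates for all $\xi$-derivatives, whereas [BP] needs only one such derivative and [PS3] permits weaker decay of the derivatives. Nothing is claimed for variable leading coefficients when $d\ge3$, or for planar symbols without a Diophantine torus.

### Method

Following Dahlberg and Trubowitz [DT], we show that a Fourier coefficient in $k$ of the eigenvalue counting function is large. The coefficient with index $\gamma\in\Gamma$ measures waves that travel from $x$ to $x+\gamma$. We take $\gamma$ close to a Diophantine direction $\omega$. Near the two momenta with velocity parallel to $\omega$, a gauge transform as in [PS3] gives constant coefficients. In case (B) this is the normal form behind KAM quasimodes [La].

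All other waves drift sideways for polynomially long times and contribute negligibly, so resonant eigenvalues never have to be computed. In case (A) the drift follows from a quantum version of Lochak's proof of Nekhoroshev stability [Lo]. In case (B) it follows because the torus and its time reversal separate the energy surface.

Long-time propagation was used for the density of states in [I1], and off-diagonal spectral asymptotics appear in [PSh]. The use of differences of phases in Section 7 develops an idea from [PS1].

## 2. Set-up

### The direction $\omega$

We arrange that there are a unit vector $\omega$, points $\eta_\pm$ and numbers $s_\pm>0$ such that, for all $x$ and all $n\in\Gamma^*\setminus0$,
$$h(x,\eta_\pm)=1,\qquad \partial_\xi h(x,\eta_\pm)=\pm s_\pm\omega,\qquad |\omega\cdot n|\ge c|n|^{1-\nu}.\tag{2}$$

In case (A), put $\nu=d$. Take $\omega$ proportional to the vector with coordinates $(1,2^{1/d},\dots,2^{(d-1)/d})$ in a basis of $\Gamma$. This vector is badly approximable [Sc, Ch. II]: it satisfies the last inequality in (2), and
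$$\operatorname{dist}(\gamma,\mathbb R\omega)\ge c|\gamma|^{-1/(d-1)}\qquad(\gamma\in\Gamma\setminus0).\tag{3}$$
The Gauss map of $\Sigma=\{h=1\}$ is a diffeomorphism. Let $\eta_\pm\in\Sigma$ be the points with normals $\pm\omega$.

In case (B), a diffeomorphism of $\mathbb T^2$ takes the vector field $\partial_\xi h(x,\xi(x))$ to $\omega_0$. After composing with an automorphism of $\Gamma$, we may assume that its lift commutes with lattice translations. The associated unitary operator preserves the bands. By coordinate invariance of pseudodifferential operators [Ku], it also preserves our assumptions on $H$. So we may assume $\partial_\xi h(x,\xi(x))=\omega_0$.

An invariant surface in a three-dimensional energy level is Lagrangian. Hence $\xi(x)=\eta_++\nabla u$ with $\eta_+$ constant and $u$ periodic. Euler's identity gives $\omega_0\cdot(\eta_++\nabla u)=m$, and Fourier series show that $u$ is constant. By evenness, (2) holds with $\omega=\omega_0/|\omega_0|$ and $\eta_-=-\eta_+$.

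### Scales

Fix $\kappa,\kappa'>0$ with $(2\nu+1)\kappa+(6\nu+2)\kappa'<\sigma$. Put
$$K=\rho^\kappa,\quad Z=\rho^{\kappa'},\quad \theta=(KZ^2)^{-\nu},\quad \theta_1=(KZ^3)^{-\nu},$$
$$L=\rho\theta,\qquad L_0=\rho\theta_1^2,\qquad W=L_0/Z.$$
Then
$$W\ge KZ\rho^{1-\sigma},\qquad Z/\theta_1\le\rho^{1/2},\qquad L_0=o(\rho\theta_1),\qquad \theta=Z^\nu\theta_1.\tag{4}$$
Throughout, $\rho$ is large and constants do not depend on $\rho$.

For Theorem 3 we also allow $H=-\Delta+V_\rho$, where $V_\rho$ is real and periodic and $|\partial^\alpha V_\rho|\le C_\alpha K^{|\alpha|}$. We count this as case (A), with $m=2$ and $\sigma=1$. All the results follow from the next statement.

**Proposition 4.** *Put $\mathsf A=\rho^{(d-1)/2}(\theta_1/Z^2)^{(d+1)/2}$. At least $\max(1,c\mathsf A)$ bands contain the interval with centre $\rho^m$ and radius $c\,\mathsf A\,\rho^{m-d}\theta_1^3Z^{-2}$.*

### Calculus

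A quantity is *negligible* if its size or norm is $O(\rho^{-N})$ for every $N$. We write $A\equiv B$ if $A-B$ is negligible. Estimates for families are always uniform in the family.

For $KZ\le\ell\le\rho$ and $\rho^{-C}\le M\le\rho^C$, let $S(M,\ell)$ be the class of periodic symbols with
$$|\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}MK^{|\alpha|}\ell^{-|\beta|}.$$
After rescaling, this is $M$ times the standard semiclassical class with parameter $K/\ell\le Z^{-1}$. We use three facts from [Z, Ch. 4].

1. If $a\in S(M,\ell)$, then $\|\operatorname{Op}a\|\le CM$.
2. If also $a\ge0$, then $\operatorname{Op}a\ge-CMK/\ell$ (the sharp Gårding inequality).
3. If $a_i\in S(M_i,\ell)$, then $\operatorname{Op}a_1\operatorname{Op}a_2\equiv\operatorname{Op}a$, where $a$ is an asymptotic sum of the Moyal series. Moreover $a-a_1a_2\in S(M_1M_2K/\ell,\ell)$.

We choose asymptotic sums so that they vanish wherever all their terms vanish.

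An operator is *carried by* a closed set $E\subset\mathbb R^d$ if it is $\equiv\operatorname{Op}a$ for some $a\in S(\rho^C,L_0)$ that vanishes for $\xi\notin E$. A product is carried by the intersection of the sets carrying its factors.

Fix an even $\phi_0\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. A family of smooth functions $f$ is *admissible* if $\operatorname{supp}f\subset[-2W,2W]$ and $\|f\|_{C^3}\le\rho^C$ for some fixed $C$. Writing $f(E)=\int\check f(t)e^{-itE}dt$, we then have $\int\langle t\rangle|\check f|\,dt\le\rho^{C'}$.

## 3. Reduction to a bounded operator

A periodic operator $A$ has fibres $A(k)$ acting on $\ell^2(k+\Gamma^*)$. We write $\mu_j$ for the $j$-th min–max value. With $\operatorname{ad}^\alpha_D$ denoting iterated commutators, we have
$$\|\langle D\rangle^{-m/2}\operatorname{ad}_D^\alpha(H)\langle D\rangle^{-m/2}\|\le C_\alpha K^{|\alpha|},\qquad H\ge c\langle D\rangle^m-C.\tag{5}$$
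Fix $R$ so large that the following hold.

- We have $h\le1/2$ for $|\xi|\le1/R$, and $h\ge2$ for $|\xi|\ge R$.
- As a form, $H\le\rho^m/2$ on the space $\mathcal H_-$ of functions with frequencies $|\xi|\le\rho/R$.
- As a form, $H\ge2\rho^m+c|D|^m$ on the space $\mathcal H_+$ of functions with frequencies $|\xi|\ge R\rho$.

Let $\mathcal S=\{\rho/(3R)\le|\xi|\le3R\rho\}$. Choose $j_1\in C_c^\infty(\mathbb R^d\setminus0;[0,1])$ equal to $1$ for $1/(3R)\le|\xi|\le4R$. Choose a smooth $j_2$ with values in $[-1,1]$, equal to $-1$ for $|\xi|\le3R$ and to $1$ for $|\xi|\ge4R$. Put
$$P_1=\rho^{1-m}j_1(D/\rho)Hj_1(D/\rho)+\rho j_2(D/\rho).$$
By the calculus, $P_1\equiv P:=\operatorname{Op}p$, where
$$p=p_0+b,\qquad p_0(x,\xi)=\rho\,(j_1^2h+j_2)(x,\xi/\rho),\qquad b\in S(\rho^{1-\sigma},\rho).$$
Here $b$ is real, $p=\rho$ for $|\xi|\ge C\rho$, and $p_0=\rho(h(x,\xi/\rho)-1)$ on $\mathcal S$.

**Lemma 5.** *Let $\rho^{-d-3}\le\delta\le1$. For almost every $k$ and every $j$,*
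$$\mu_j(P(k))\le-\delta\ \Rightarrow\ \lambda_j(k)\le\rho^m-\tfrac12\delta\rho^{m-1},$$
$$\mu_j(P(k))>\delta\ \Rightarrow\ \lambda_j(k)>\rho^m+\tfrac12\delta\rho^{m-1}.$$

*Proof.* Let $J=\min(1,(3R\rho/|D|)^{m/2})$ and $P_2=J(\rho^{1-m}H-\rho)J$. For $0\le s\le1$ put $Q_s=P_1+s(P_2-P_1)$. Then
$$Q_s\le-c\rho\ \text{ on }\mathcal H_-,\qquad Q_s\ge c\rho\ \text{ on }\mathcal H_+,\qquad 1_{\mathcal S}(D)(P_2-P_1)1_{\mathcal S}(D)=0.$$
In particular, the spectrum of $Q_s(k)$ below $c\rho$ is discrete. By (5), $\|Q_s\|\le C\rho$, and the part of $Q_s$ that shifts frequencies by $n\in\Gamma^*$ has norm $O(\rho\langle n/K\rangle^{-N})$ for every $N$.

Let $\psi_1,\psi_2$ be real smooth functions, constant near infinity, with $\psi_2=1$ near $\operatorname{supp}\psi_1$. Assume both are supported in $|\xi|<1/R$, or both in $|\xi|>R$. For $\Psi_i=\psi_i(D/\rho)$, summing over $n$ gives
$$\|[Q_s,\Psi_1]\|\le CK^{d+1}\le C\rho/Z,\qquad [Q_s,\Psi_1](1-\Psi_2)\equiv0.$$
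Let $u$ be a unit eigenvector of $Q_s(k)$ with eigenvalue in $[-2,2]$. Then $c\rho\|\Psi_1u\|^2\le|\langle[Q_s,\Psi_1]u,\Psi_1u\rangle|$. So $\|\Psi_1u\|\le CZ^{-1}\|\Psi_2u\|$ up to a negligible error.

Iterating with nested cut-offs shows that $u$ is negligible outside $\mathcal S$. Hence $\langle(P_2-P_1)u,u\rangle$ is negligible. The Lipschitz function $s\mapsto\mu_j(Q_s(k))$ therefore has negligible derivative while it lies in $[-2,2]$. So the two hypotheses imply $\mu_j(P_2(k))\le-\delta/2$ and $\mu_j(P_2(k))>\delta/2$, respectively.

Finally, $J(k)$ is a contraction and a bijection onto the form domain of $H(k)$. The min–max principle transfers both inequalities to $\rho^{1-m}H(k)-\rho$. ∎

## 4. Ellipticity and a normal form

Let $P'\equiv\operatorname{Op}p'$ be self-adjoint, with $p'\in S(\rho,L_0)$ real and $\partial_\xi p'\in S(1,L_0)$. Call a closed set $E$ *elliptic* for $p'$ if, for all $x$ and all $\xi\in E$,
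$$|p'|\ge cL_0,\qquad |\partial_x^\alpha p'|\le C_\alpha K^{|\alpha|}|p'|.$$

**Lemma 6.** *Let $E$ be elliptic and $f$ admissible.*

(a) *If $A$ is carried by $E$, then $Af(P')\equiv0\equiv f(P')A$.*

(b) *If $B$ is bounded and $[P',B]$ is carried by $E$, then $[f(P'),B]\equiv0$.*

*Proof.* Put $\Pi=1_{[-2W,2W]}(P')$. If $a\in S(1,L_0)$ is supported in $E$, then $a_1=L_0a/p'$ belongs to $S(1,L_0)$, and
$$\operatorname{Op}a\equiv L_0^{-1}\operatorname{Op}(a_1)P'+Z^{-1}\operatorname{Op}a_2$$
with $a_2\in S(1,L_0)$ supported in $E$. Indeed, on $E$ we have $|\partial_x^\alpha\partial_\xi^\beta p'|\le CK^{|\alpha|}L_0^{-|\beta|}|p'|$. So the Moyal term of order $j$ for $a/p'$ and $p'$ lies in $S((K/L_0)^j,L_0)$.

Since $\|P'\Pi\|\le2L_0/Z$, induction on $N$ gives $\|\operatorname{Op}(a)\Pi\|=O(Z^{-N})$ for all such $a$. Taking adjoints as well, we get $A\Pi\equiv0\equiv\Pi A$. This proves (a).

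For (b), Duhamel's formula now gives $[f(P'),B]\Pi\equiv0\equiv\Pi[f(P'),B]$. Also $(1-\Pi)[f(P'),B](1-\Pi)=0$. ∎

Now suppose that $h(x,\eta_*)=1$ and $\partial_\xi h(x,\eta_*)=\omega_*$ for all $x$. Let $r\ge\theta_1$ and $T\ge1$ satisfy $TKr\le Z^{-1}$. Put
$$\xi_*=\rho\eta_*,\quad \ell=\rho r,\quad p_*(\xi)=\omega_*\cdot(\xi-\xi_*),\quad \mathcal B_s=\{|\xi-\xi_*|\le s\ell\}.$$
Let $\mathcal A$ be the operation that multiplies the $n$-th Fourier coefficient in $x$ by $\phi_0(2T\omega_*\cdot n)$.

**Lemma 7.** *There is a periodic unitary operator $U$ with the following properties.*

(a) *If $a\in S(1,\ell)$, then $U\operatorname{Op}(a)U^*\equiv\operatorname{Op}a'$, where $a'\in S(1,\ell)$ and $\operatorname{supp}a'\subset\operatorname{supp}a$.*

(b) *$U^*PU\equiv\operatorname{Op}p'$, where $p'$ is real and $p'-p\in S(r\ell,\ell)$.*

(c) *On $\mathcal B_3$, the symbol $p'$ contains only Fourier modes with $|\omega_*\cdot n|<1/T$, and $p'-\mathcal Ap$ satisfies the estimates of $S(r\ell/Z,\ell)$.*

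*Proof.* We have $\mathcal Ay(x)=\int k_0(t)y(x-Tt\omega_*)\,dt$, where $k_0$ is a fixed real Schwartz function with integral $1$. Put $k_1(t)=\int_{-\infty}^tk_0-1_{t>0}$ and
$$\mathcal Gy(x)=T\int k_1(t)y(x-Tt\omega_*)\,dt.$$
Then $\omega_*\cdot\partial_x\mathcal Gy=\mathcal Ay-y$. The map $\mathcal A$ preserves $S(M,\ell)$, and $\mathcal G$ maps it to $S(TM,\ell)$.

Let $q$ be $p-p_*$ multiplied by a cut-off at scale $\ell$ that equals $1$ near $\mathcal B_4$ and is supported in $\mathcal B_5$. Taylor's formula and $\rho^{1-\sigma}\le r\ell$ give $q\in S(r\ell,\ell)$.

For real $y\in S(r\ell,\ell)$ supported in $\mathcal B_4$, put $U=\exp(i\operatorname{Op}\mathcal Gy)$. Let $\mathcal Da$ be the symbol of $i[\operatorname{Op}a,\operatorname{Op}\mathcal Gy]$ given by the calculus. Since $TKr\le Z^{-1}$, the map $\mathcal D$ takes $S(M,\ell)$ to $S(M/Z,\ell)$. It does not enlarge supports. By Taylor's formula and unitarity, $U^*\operatorname{Op}(a)U$ has symbol $\sim\sum_j\mathcal D^ja/j!$ up to a negligible operator. The same holds for $U\operatorname{Op}(a)U^*$ with $-\mathcal D$. This proves (a).

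Modulo negligible symbols, $\mathcal Dp=\mathcal Ay-y+\mathcal Dq$. Hence (b) holds with
$$p'=p-y+\mathcal Ay+\mathcal R(y),\qquad \mathcal R(y)\sim\sum_{j\ge1}\mathcal D^j\Big(\frac q{j!}+\frac{\mathcal Ay-y}{(j+1)!}\Big)\in S(r\ell/Z,\ell).$$
Term by term, $y-\tilde y\in S(M,\ell)$ implies $\mathcal R(y)-\mathcal R(\tilde y)\in S(M/Z,\ell)$.

Let $\psi(\xi)\in S(1,\ell)$ be a real cut-off, equal to $1$ on $\mathcal B_3$ and supported in $\mathcal B_4$. Define $y_0=0$ and $y_{j+1}=\psi\,(q+\mathcal R(y_j))$. Then $y_{j+1}-y_j\in S(r\ell Z^{-j},\ell)$. An asymptotic sum $y$ of these differences satisfies $y=\psi\,(q+\mathcal R(y))$ modulo a negligible symbol. After a negligible change of $p'$, we obtain on $\mathcal B_3$
$$p'=p_*+\mathcal Ay,\qquad p'-\mathcal Ap=\mathcal A(y-q).$$
This proves (c). ∎

Apply Lemma 7 at $\xi_\pm=\rho\eta_\pm$, with $r=\theta$ and $T=(KZ)^{\nu-1}$. Call the resulting unitaries $U_\pm$. By (2), every remaining mode $n\ne0$ has $|n|\ge cKZ$, so these modes are negligible.

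Let $g_\pm(\xi)$ be the $x$-average of $p'$, and put $\chi_\pm(\xi)=\chi((\xi-\xi_\pm)/L)$. Then
$$U_\pm^*PU_\pm\,\chi_\pm(D)\equiv g_\pm(D)\chi_\pm(D).\tag{6}$$
By Lemma 7(c), Taylor's formula and (4),
$$g_\pm(\xi_\pm+Lz)=L\big(\pm s_\pm\,\omega\cdot z+\theta\, q_\pm(z)\big),\qquad q_\pm\to\tfrac12\langle\mathsf H_\pm z,z\rangle\ \text{ in }C^\infty(|z|\le3).\tag{7}$$
Here $\mathsf H_\pm$ is the $x$-average of $\partial_\xi^2h(x,\eta_\pm)$. It is positive definite on $\omega^\perp$.

Define
$$B_\pm=U_\pm\chi_\pm(D)U_\pm^*,\qquad B_0=I-B_+-B_-.$$
By (6) and its adjoint, these operators commute with $P$ up to negligible errors. By Lemma 7(a), $B_0\equiv(I-B_+)(I-B_-)$ is carried by the set where $|\xi-\xi_+|\ge L$ and $|\xi-\xi_-|\ge L$.

## 5. Confinement of the momentum

**Lemma 8.** *There are $O(\rho^d)$ operators $B_j\in\operatorname{Op}S(1,L_0)$, $j\ge1$, closed sets $G_j$ and unit vectors $v_j\perp\omega$ with the following properties. For admissible $f$,*
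$$f(P)B_0\equiv\sum_{j\ge1}f(P)B_j,\qquad 1_{\mathbb R^d\setminus G_j}(D)f(P)B_j\equiv0.\tag{8}$$
*Moreover, $v_j\cdot\partial_\xi p(x,\xi)\ge4\theta_1$ whenever $\operatorname{dist}(\xi,G_j)\le\rho\theta_1$.*

It suffices to define the $B_j$ up to negligible errors.

*Proof in case (B).* Write $\xi=s\eta_++tv$, where $v\perp\omega$ is a unit vector. Then $h(x,s\eta_+)=|s|^m$. The derivative $\partial_th$ vanishes exactly where the normal to the level curve is $\pm\omega$. By strict convexity and (2), this is exactly on the line $t=0$, and there $\partial_t^2h>0$. Hence
$$\partial_tp_0/t\ge c/\rho\quad\text{on }\mathcal S.$$
For $\xi\in\mathcal S$ with $|t|\le L$, the function $p_0-\rho(|s/\rho|^m-1)$ and all its $x$-derivatives are $O(\theta L)$. It follows that $|p|\ge cL$ on
$$E=\{|\xi|\le\rho/R\}\cup\{|\xi|\ge R\rho\}\cup\{|t|\le L/4,\ |\xi-\xi_+|\ge L,\ |\xi-\xi_-|\ge L\},$$
and that $E$ is elliptic for $p$.

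Let $\vartheta$ be a fixed smooth function of $t/L$, equal to $0$ for $t\le-L/4$ and to $1$ for $t\ge L/4$. Put $B_1=B_0\vartheta(D)$ and $B_2=B_0-B_1$. The commutator $[P,B_1]\equiv B_0[P,\vartheta(D)]$ is carried by $E$. So $f(P)B_1\equiv B_1f(P)$ by Lemma 6(b).

The operator $B_1$ is carried by $E\cup G^\circ$, where $G^\circ=\{t\ge L/4,\ \rho/R\le|\xi|\le R\rho\}$. Let $G_1$ be the closed $L_0$-neighbourhood of $G^\circ$. Choose $\psi(\xi)\in S(1,L_0)$ supported in $G_1$ and equal to $1$ near $G^\circ$. Lemma 6(a) gives $(1-\psi(D))B_1f(P)\equiv0$, which proves (8) for $B_1$.

Within distance $\rho\theta_1$ of $G_1$ we have $\xi\in\mathcal S$ and $t\ge L/8$. There $\partial_tp\ge c\theta-C\rho^{-\sigma}\ge4\theta_1$. So we take $v_1=v$. The argument for $B_2$ is the same, with $v_2=-v$. ∎

*Proof in case (A).* The set $\{\operatorname{dist}(\xi,\rho\Sigma)\ge L_0\}$ is elliptic for $p$. Take a partition of unity $\chi_j(\xi)$, bounded in $S(1,L_0)$, with bounded overlap and supports of diameter at most $L_0$. Put $B_j=B_0\chi_j(D)$.

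By Lemma 6(a), we need only keep those $j$ for which $\operatorname{supp}\chi_j$ lies within $2L_0$ of a point $\xi^\circ\in\rho\Sigma$. We may also assume $|\xi^\circ-\xi_\pm|\ge L/2$ for both signs, since otherwise $B_j\equiv0$. The unit normal $\mathsf n$ at $\xi^\circ$ then satisfies $\operatorname{dist}(\mathsf n,\mathbb R\omega)\ge c\theta$.

**Step 1: a nearby periodic direction.** Put $Y=KZ^3$, so that $\theta_1=Y^{-d}$. Apply Minkowski's theorem to a cylinder of radius $1/Y$ about $\mathbb R\mathsf n$. It gives $\gamma_*\in\Gamma\setminus0$ with
$$|\gamma_*|\le CY^{d-1},\qquad \Big|\frac{\gamma_*}{|\gamma_*|}-\mathsf n\Big|\le\frac2{Y|\gamma_*|}.$$
Let $\eta_*\in\Sigma$ be the point with normal $\gamma_*/|\gamma_*|$. Apply Lemma 7 there, with
$$r=\frac{C_1}{Y|\gamma_*|},\qquad T=C_1|\gamma_*|,$$
where $C_1$ is a large constant. This is allowed because $r\ge\theta_1$ and $TKr=C_1^2Z^{-3}$. Note that $\operatorname{supp}\chi_j\subset\mathcal B_{C/C_1}$, with $C$ independent of $C_1$.

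Since $\gamma_*\cdot n\in2\pi\mathbb Z$, the inequality $|\omega_*\cdot n|<1/T$ forces $\omega_*\cdot n=0$. With $z=(\xi-\xi_*)/\ell$, we therefore have on $\mathcal B_3$
$$\omega_*\cdot\partial_xp'=0,\qquad p'=p_*+r\ell\big(\tfrac12\langle h''(\eta_*)z,z\rangle+o(1)\big).\tag{9}$$
Also $|\partial_x^\alpha p'|\le C_\alpha r\ell K^{|\alpha|}$ there for $\alpha\ne0$.

**Step 2: confinement.** If $|p_*|\le r\ell$, then $|\omega_*\cdot z|\le r$, so $z$ is almost tangent to $\Sigma$. Choose $c_1>0$ small and then $c_2>0$ small, depending only on $h$. By (9) and convexity, $|p'|\ge cr\ell\ge cL_0$ on both of the sets
$$E_1=\{1\le|z|\le2,\ |p_*|\le2c_1r\ell\},\qquad E_2=\{|z|\le2c_2,\ |p_*|\ge c_1r\ell\}.$$
So both are elliptic for $p'$.

Put $P'=U^*PU$ and define
$$a=\phi_0\big(p_*/(c_1r\ell)\big)\chi(z),\qquad \chi_{\rm in}=\chi(z/c_2),\qquad\chi_{\rm out}=\chi(z/2).$$
On $|z|<1$, the symbol $a$ is a function of $\omega_*\cdot\xi$ alone. There every term of the Moyal series of $[P',a(D)]$ contains a factor $(\omega_*\cdot\partial_x)^ip'$ with $i\ge1$, and so vanishes. Thus $[P',a(D)]$ is carried by $E_1$. Moreover, $(1-a)\chi_{\rm in}$ is supported in $E_2$. Lemma 6 gives
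$$f(P')\chi_{\rm in}(D)\equiv f(P')a(D)\chi_{\rm in}(D)\equiv a(D)f(P')\chi_{\rm in}(D).$$
Hence $(1-\chi_{\rm out}(D))f(P')\chi_{\rm in}(D)\equiv0$.

Take $C_1$ so large that $\operatorname{supp}\chi_j\subset\mathcal B_{c_2/2}$. By Lemma 7(a), $U\chi_{\rm in}(D)U^*B_j\equiv B_j$, and $U\chi_{\rm out}(D)U^*$ is carried by $\mathcal B_4$. So (8) holds with $G_j=\mathcal B_5$.

**Step 3: transversality.** Let $\delta_*=\operatorname{dist}(\gamma_*/|\gamma_*|,\mathbb R\omega)$. We claim that $\delta_*\ge cZr$. If $r\le\theta/Z$, this follows from $\delta_*\ge c\theta-Cr$. Otherwise $|\gamma_*|\le CZ/(Y\theta)$, and (3) gives
$$(\delta_*/r)^{d-1}\ge cY^{d-1}/|\gamma_*|\ge cY^d\theta/Z=cZ^{d-1}.$$

Let $v_j$ be the normalized projection of $\gamma_*$ onto $\omega^\perp$. The ball $\mathcal B_6$ contains the $\rho\theta_1$-neighbourhood of $G_j$, and on it $\partial_\xi p=\omega_*+O(r)$. So there $v_j\cdot\partial_\xi p\ge cZr-Cr\ge4\theta_1$. ∎

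## 6. Propagation and a trace formula

Let $X=\chi(D/(C_0\rho))$, with $C_0$ so large that $p=\rho$ for $|\xi|\ge C_0\rho/2$. Put $e_y=X\delta_y$, where $\delta_y$ is the Dirac mass. For a bounded periodic operator $A$ and $\gamma\in\Gamma$, define
$$\tau_\gamma(A)=\frac1{|\Omega^*|}\int_{\Omega^*}e^{ik\cdot\gamma}\operatorname{tr}(XAX)(k)\,dk=\int_\Omega\langle Ae_y,e_{y+\gamma}\rangle\,dy.$$
The second equality follows by writing the kernel of $XAX$ in terms of its fibre matrices. We have $|\tau_\gamma(A)|\le C\rho^d\|A\|$.

Fix $\gamma_1\in\Gamma\setminus0$, independent of $\rho$. By (2) it is not parallel to $\omega$. Choose $\gamma_0\in\Gamma$ within distance $O(1)$ of $(Z/\theta_1)\omega$, and put
$$\mathcal C=\{j\gamma_0+j'\gamma_1:\ j\in\mathbb Z,\ 1\le j\le Z,\ j'=0,\pm1\}.$$
Each $\gamma\in\mathcal C$ satisfies $1/\theta_1\le|\gamma|\le CZ^2/\theta_1$ and makes an angle $O(\theta_1/Z)$ with $\omega$. Finally, put
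$$\phi=\phi_0(\cdot/W),\qquad t_0=\frac{4Z}{W\theta_1}=\frac{4Z^2}{\rho\theta_1^3}.$$
By (4), $\rho^{-1}\le t_0\le4\rho^{1/2}$.

**Lemma 9.** *Fix $N$. Then $\tau_\gamma(e^{-itP}\phi(P)B_0)$ is negligible in each of the following cases:*

(a) *$\gamma=0$ and $t_0\le|t|\le\rho^N$;*

(b) *$\gamma\in\mathcal C$ and $|t|\le\rho^N$.*

*Proof.* We begin with spatial localization. For $\alpha\ne0$ we have $\|\operatorname{ad}_x^\alpha(P/W)\|\le C_\alpha W^{-|\alpha|}$. By Duhamel's formula and Fourier inversion, the same bounds hold for $F(P/W)$ whenever $F$ is fixed and $F'\in C_c^\infty$. They also hold for $B_j$. Since $\||x-y|^ie_y\|\le C_i\rho^{d/2-i}$ for all $i\geq0$, we conclude that
$$e_y,\quad F(P/W)e_y,\quad \phi(P)B_je_y\quad\text{are negligible outside }|x-y|\le Z/(2W).\tag{10}$$

The functions $e^{-itE}\phi(E)$ with $|t|\le\rho^N$ are admissible. By Lemma 8, it suffices to show that $\langle u(t),e_{y+\gamma}\rangle$ is negligible, where $u(t)=e^{-itP}\phi(P)B_je_y$. We treat $t\ge0$. For $t\le0$, replace $P$ and $v_j$ by $-P$ and $-v_j$.

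**The weight.** Fix $c_0>0$ with $c_0|\partial_\xi p|\le1$, and put $v=v_j-c_0\theta_1\omega$. Then $v\cdot\partial_\xi p\ge3\theta_1$ within distance $\rho\theta_1$ of $G_j$. For an integer $n\ge2$, define
$$s(x,t)=W\big(v\cdot(x-y)-\theta_1t\big)+2Z,\qquad w_1(s)=\langle s\rangle^{-n},\qquad w(s)=\int_s^\infty w_1^2.$$
We regard $w$ and $w_1$ as multiplication operators through $s(x,t)$.

The kernel $\mathcal K$ of $P-\rho$ satisfies $|\mathcal K(x,x')|\le C_i\rho^{d+1}\langle\rho(x-x')\rangle^{-i}$ for all $i$. The operator $\mathsf V=\operatorname{Op}(v\cdot\partial_\xi p)$ has kernel $iv\cdot(x'-x)\mathcal K(x,x')$. Also,
$$\frac{w(s')-w(s)}{w_1(s)w_1(s')}=-(s'-s)+O\big(|s-s'|^2\langle s-s'\rangle^{C_n}\big).$$
Schur's test therefore gives
$$i[P,w]=-Ww_1(\mathsf V+\mathsf R)w_1,\qquad\|\mathsf R\|\le C_nW/\rho=o(\theta_1).$$
Consequently,
$$\frac d{dt}\langle wu,u\rangle=-W\big\langle(\mathsf V+\mathsf R-\theta_1)w_1u,\ w_1u\big\rangle.\tag{11}$$

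**Positivity.** By (8), $u(t)$ has frequencies in $G_j$, up to a negligible error. The Fourier transform of $\langle s\rangle^{-n}$ decays rapidly. So, up to a negligible error, $w_1u$ has frequencies within $WZ=L_0$ of $G_j$.

Take $\psi(\xi)\in S(1,\rho\theta_1)$ with $0\le\psi\le1$, equal to $1$ within $\rho\theta_1/2$ of $G_j$ and supported within $\rho\theta_1$ of $G_j$. With negligible error, we may replace $\mathsf V$ in (11) by $\operatorname{Op}(\psi\,v\cdot\partial_\xi p+1-\psi)$. By the sharp Gårding inequality and (4), this operator is at least
$$3\theta_1-CK/(\rho\theta_1)\ge2\theta_1.$$
So (11) is bounded above by a negligible quantity.

**Conclusion.** At $t=0$ we have $s\ge Z$ on $|x-y|\le Z/(2W)$. Using (10) and integrating (11), we obtain
$$\langle wu(t),u(t)\rangle\le C_n\rho^dZ^{1-2n}\qquad(0\le t\le\rho^N).$$
In case (a), $s(y,t)\le-2Z$. In case (b), $v\cdot\gamma\le-c_0\theta_1|\gamma|/2\le-c_0/2$, so $s(y+\gamma,t)\le-2Z$ by (4). In both cases $w\ge c_n$ on $|x-y-\gamma|\le Z/(2W)$. By (10),
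$$|\langle u(t),e_{y+\gamma}\rangle|\le C_n\rho^dZ^{1/2-n}.$$
Since $n$ is arbitrary, the lemma follows. ∎

Let $\mathsf N(E,k)=\#\{j:\mu_j(P(k))\le E\}$, and let $\overline{\mathsf N}(E)$ be its average over $k$. Define
$$\widehat{\mathsf N}(\gamma)=\frac1{|\Omega^*|}\int_{\Omega^*}e^{ik\cdot\gamma}\mathsf N(0,k)\,dk,\qquad I_\pm(\gamma)=\int_{g_\pm\le0}e^{i\gamma\cdot\xi}\chi_\pm(\xi)\,d\xi.$$

**Lemma 10.** (a) *If $\rho^{-d-3}\le\delta\le1$, then $\overline{\mathsf N}(\delta)-\overline{\mathsf N}(-\delta)\le C\delta\rho^dt_0$.*

(b) *If $\gamma\in\mathcal C$, then $|\Omega^*|\,\widehat{\mathsf N}(\gamma)=I_+(\gamma)+I_-(\gamma)+O(\rho^{-2})$.*

*Proof.* Since $(1-X^2)(P-\rho)\equiv0$, the projection $\Pi_-=1_{(-\infty,\rho/2]}(P)$ satisfies $(1-X^2)\Pi_-\equiv0$. Its fibres therefore have rank $O(\rho^d)$. So if $F$ is bounded and vanishes on $[\rho/2,\infty)$, omitting $X$ from $\tau_\gamma(F(P))$ causes a negligible error.

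For admissible $f$, (6) and Duhamel's formula give $f(P)B_\pm\equiv U_\pm(f(g_\pm)\chi_\pm)(D)U_\pm^*$. The fibres of the right side have rank $O(\rho^d)$, and $(1-X)U_\pm\chi_\pm(D)\equiv0$. Cyclicity of the trace gives
$$\tau_\gamma(f(P)B_\pm)\equiv\frac1{|\Omega^*|}\int e^{i\gamma\cdot\xi}f(g_\pm)\chi_\pm\,d\xi.\tag{12}$$
If moreover $\operatorname{supp}f\subset[-W,W]$, then
$$\tau_\gamma(f(P)B_0)=\int\check f(t)\,\tau_\gamma\big(e^{-itP}\phi(P)B_0\big)\,dt.\tag{13}$$
The range $|t|\ge\rho^N$ contributes $O(\rho^{C-N})$, where $N$ is arbitrary.

(a) Take $f=\phi_0(\cdot/\delta)$, so that $|\check f|\le C\delta$. For $\gamma=0$, Lemma 9(a) bounds (13) by $C\delta t_0\rho^d$. By (7), the integral in (12) is $O(\delta L^{d-1})$, which is smaller.

(b) Fix a smooth $0\le F\le1$, equal to $1$ on $(-\infty,-1/2]$ and to $0$ on $[1/2,\infty)$. Put $\delta_0=\rho^{-d-3}$. By (a),
$$\widehat{\mathsf N}(\gamma)=\tau_\gamma(F(P/\delta_0))+O(\rho^{-2}).$$
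By (10), $\tau_\gamma(F(P/W))$ is negligible. The function $f=F(\cdot/\delta_0)-F(\cdot/W)$ is admissible, and for it (13) is negligible by Lemma 9(b).

It remains to evaluate (12) for this $f$. The term containing $F(g_\pm/W)\chi_\pm\in S(1,W)$ is negligible, by integration by parts. Replacing $F(g_\pm/\delta_0)$ by $1_{g_\pm\le0}$ costs $O(\delta_0L^{d-1})$. ∎

## 7. A large Fourier coefficient

**Lemma 11.** *There is $\gamma\in\mathcal C$ with $|\widehat{\mathsf N}(\gamma)|\ge c\mathsf A$.*

*Proof.* **Stationary phase.** Write $z=z'+z_d\omega$ with $z'\perp\omega$. Write $\gamma=\gamma_d(\omega+\theta u)$ with $u\perp\omega$. For $\gamma\in\mathcal C$ we have $u=o(1)$ and $\Lambda:=L\theta\gamma_d\to\infty$.

By (7) and the implicit function theorem, on $\operatorname{supp}\chi$ the condition $g_\pm(\xi_\pm+Lz)\le0$ reads $\pm z_d\le-\theta\varphi_\pm(z')$. Here $\varphi_\pm$ converges in $C^\infty(|z'|\le5/2)$ to the positive definite form $\langle\mathsf H_\pm z',z'\rangle/(2s_\pm)$. Repeated integration by parts in $z_d$ gives
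$$I_\pm(\gamma)\equiv\pm\frac{L^{d-1}}{i\gamma_d}e^{i\gamma\cdot\xi_\pm}\int e^{i\Lambda(u\cdot z'\mp\varphi_\pm(z'))}a_\pm(z')\,dz'.$$
The amplitudes $a_\pm$ are bounded in $C^\infty$, supported in $|z'|\le2$, and equal to $1$ for $|z'|\le1/2$.

Each phase has exactly one critical point. It is nondegenerate and tends to $0$. The critical value is $\pm\varphi_\pm^*(\pm u)$, where $*$ denotes the Legendre transform. Since $L/\theta=\rho$, stationary phase yields
$$|I_++I_-|=\rho^{\frac{d-1}2}\gamma_d^{-\frac{d+1}2}\Big(\big|C_+e^{i\Phi(\gamma)}+C_-\big|+o(1)\Big).\tag{14}$$
Here $C_\pm\neq0$ are independent of $\rho$, and
$$\Phi(\gamma)=\gamma\cdot(\xi_+-\xi_-)+L\theta\gamma_d\,\Theta(u),\qquad\Theta(u)=\varphi_+^*(u)+\varphi_-^*(-u).$$
Near $0$, the function $\Theta$ is bounded in $C^\infty$ and has uniformly positive definite Hessian. The function $\Phi$ is defined for all real $\gamma$ with $\gamma_d>0$ and $u$ small, and it is homogeneous of degree one.

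With $\Phi_0=\arg(-C_-/C_+)$ we have
$$|C_+e^{i\Phi}+C_-|\ge c\operatorname{dist}(\Phi-\Phi_0,2\pi\mathbb Z).$$
We show that this distance is bounded below for some $\gamma\in\mathcal C$.

**Absence of cancellation.** For $|t|\le1$ put $\mathsf f(t)=\Phi(\gamma_0+t\gamma_1)$. Differentiation gives
$$\mathsf f''(t)=\frac\rho{\gamma_d}\langle\Theta''(u)e,e\rangle,\qquad e=\gamma_1'-(\gamma_1\cdot\omega)\theta u,$$
where $\gamma_d$ and $u$ are evaluated at $\gamma_0+t\gamma_1$, and $\gamma_1'\neq0$ is the projection of $\gamma_1$ onto $\omega^\perp$. All $t$-derivatives of $u$ are bounded, because $\theta|\gamma_0|\ge1$. Hence $\Lambda_1:=\mathsf f''(0)$ satisfies
$$\Lambda_1\asymp\rho/|\gamma_0|,\qquad c\rho^{1/2}\le\Lambda_1\le\rho,\qquad|\mathsf f^{(i)}|\le C_i\Lambda_1\quad(i\ge2).$$
For real $j\ge1$, homogeneity gives
$$\mathsf G(j):=\Phi(j\gamma_0+\gamma_1)+\Phi(j\gamma_0-\gamma_1)-2\Phi(j\gamma_0)=\frac1j\int_{-1}^1(1-|t|)\,\mathsf f''(t/j)\,dt.$$
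Therefore, for each fixed $n$,
$$\mathsf G^{(n)}(j)=(-1)^nn!\,\Lambda_1j^{-n-1}\big(1+O(1/j)\big).$$

Fix $n$ with $1/(n+1)<\kappa'$, and put $j_0=\lceil(n!\Lambda_1)^{1/(n+1)}\rceil$. Then $j_0\to\infty$ and $j_0+n\le Z$. The $n$-th forward difference of $\mathsf G$ at $j_0$ has modulus $1+o(1)$. So its distance from $2\pi\mathbb Z$ is at least $1/2$.

This difference is an integer combination of the numbers $\Phi(\gamma)$, $\gamma\in\mathcal C$. The coefficients sum to $0$, and their absolute values sum to $2^{n+2}$. Hence some $\gamma\in\mathcal C$ has $\operatorname{dist}(\Phi(\gamma)-\Phi_0,2\pi\mathbb Z)\ge2^{-n-3}$.

For this $\gamma$, (14) gives $|I_++I_-|\ge c\mathsf A$. By (4), $Z^2/\theta_1\le\rho$, so $\mathsf A\ge\rho^{-1}$. Lemma 10(b) completes the proof. ∎

## 8. Proofs of the main results

**Proof of Proposition 4.** The function $\mathsf N(0,\cdot)-\overline{\mathsf N}(0)$ has mean zero. By Lemma 11, the mean of its absolute value is at least $4c_3\mathsf A$ for some $c_3>0$. So its positive and negative parts each have mean at least $2c_3\mathsf A$.

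Put $\delta=c_4\mathsf A/(\rho^dt_0)$ with $c_4$ small. Then $\rho^{-d-3}\le\delta\le1$, and Lemma 10(a) gives $\overline{\mathsf N}(\delta)-\overline{\mathsf N}(-\delta)\le c_3\mathsf A$. Hence there are sets of positive measure of points $k_1$ and $k_2$ with
$$\mathsf N(-\delta,k_1)\ge\overline{\mathsf N}(0)+c_3\mathsf A,\qquad\mathsf N(\delta,k_2)\le\overline{\mathsf N}(0)-c_3\mathsf A.$$
At least $\max(1,2c_3\mathsf A)$ integers $j$ satisfy $\mathsf N(\delta,k_2)<j\le\mathsf N(-\delta,k_1)$. For each of them, $\mu_j(P(k_1))\le-\delta$ and $\mu_j(P(k_2))>\delta$. By Lemma 5 and the continuity of $\lambda_j$, the $j$-th band contains the interval with centre $\rho^m$ and radius
$$\tfrac12\delta\rho^{m-1}=c\,\mathsf A\,\rho^{m-d}\theta_1^3Z^{-2}.\qquad∎$$

Up to a constant factor, this radius equals
$$\rho^{\,m-\frac{d+1}2}\,K^{-\nu(d+7)/2}\,Z^{-C(d,\nu)}.\tag{15}$$

**Proof of Theorem 1.** In Proposition 4, take $\kappa$ and $\kappa'$ sufficiently small in terms of $\varepsilon$. ∎

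**Proof of Theorem 3.** Choose $\chi$ even and put $V_\rho=\chi(D/K)V$. This function is real and periodic, and
$$|\partial^\alpha V_\rho|\le C_\alpha K^{|\alpha|},\qquad\|V-V_\rho\|_\infty\le CK^{-s}.$$
The hypothesis on $s$ is equivalent to
$$\frac1{2d+1}\Big(s-\frac{d(d+7)}2\Big)>\frac{d-3}2.$$
So we can choose $\kappa<1/(2d+1)$, and then $\kappa'$ small, such that $K^{-s}$ is of smaller order than (15) with $m=2$ and $\nu=d$. Replacing $V_\rho$ by $V$ moves every Bloch eigenvalue by at most $CK^{-s}$. The band supplied by Proposition 4 therefore still contains $\rho^2$. ∎

**Proof of Corollary 2.** We use the smooth KAM theorem in the following form [Sa]. Suppose a smooth Hamiltonian near $\mathbb T^2\times\{\eta\}$ equals $1+\omega_0\cdot(\xi-\eta)+O(|\xi-\eta|^2)$, with $\omega_0$ Diophantine and with positive definite Hessian in $\xi$. Then every sufficiently $C^\infty$-close Hamiltonian has a nearby smooth invariant graph, on which the flow is smoothly conjugate to the linear flow with frequency $\omega_0$.

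Suppose $h$ has a Diophantine torus. In the coordinates of Section 2, (2) and strong convexity show that $h^{2/m}$ has the required form. For a nearby homogeneous symbol $\tilde h$, the theorem gives an invariant graph of $\tilde h^{2/m}$. This graph has a dense orbit, so it lies in one energy level. A dilation in $\xi$ moves it into $\{\tilde h=1\}$. There the flows of $\tilde h$ and $\tilde h^{2/m}$ differ by a constant rescaling of time. This proves openness.

If $h=h(\xi)$, take $\mathbb T^2\times\{\eta\}$ with $h(\eta)=1$ and $\nabla h(\eta)$ Diophantine.

If $h=|\xi|^2/(f_1+f_2)$, then $\xi_1^2-f_1h$ is a first integral. For small $|E|$, the graph
$$\xi=\big((f_1+E)^{1/2},\ (f_2-E)^{1/2}\big)$$
is a regular invariant torus. By the Liouville–Arnold theorem, the flow on it is smoothly conjugate to a linear flow. Its rotation number is the ratio of $\int_0^1(f_1+E)^{-1/2}$ to $\int_0^1(f_2-E)^{-1/2}$. This ratio is continuous and strictly monotone in $E$, so it is Diophantine for some $E$.

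The remaining assertions follow from Theorem 1(B) with $h=\xi\cdot G(x)\xi$. For the Laplace–Beltrami operator, first conjugate by the square root of the Riemannian density. ∎
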